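\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vv}{\vc{v}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\br}{\Ov{\vr}}
\newcommand{\bt}{\Ov{\vt}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\tn}[1]{\mathbb{#1}}
\newcommand{\D}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1}\medskip}


\begin{document}

\title{Non-uniqueness of weak solutions for viscous, compressible and heat-conducting liquids}
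\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that finite energy weak solutions of the Navier--Stokes--Fourier system are not unique for liquids whose viscosity falls off fast enough with the temperature. In any smooth bounded domain, and with no external force, a constant density, a constant temperature and a small piecewise smooth velocity may give rise to uncountably many solutions. On an initial time interval, all of them are bounded, free of vacuum, strong for $t>0$, and satisfy the local balances of energy and entropy as equalities. The data with uncountably many solutions are dense in the energy space. The result covers the Arrhenius law, and power laws at large Prandtl number.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{i}

Let a compressible fluid, endowed with viscosity and heat conduction, fill a bounded domain $\Omega\subset R^3$. If no force is applied, its density $\vr$, velocity $\vu$ and temperature $\vt$ obey the \emph{Navier--Stokes--Fourier system}
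\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad p&=\Div\tn S,\label{i2}\\
\partial_t(\vr e)+\Div(\vr e\vu)-\Div(\kappa(\vt)\Grad\vt)&=\tn S:\Grad\vu-p\,\Div\vu,\label{i3}
\end{align}
where
\[
\tn S=\tn S(\vt,\Grad\vu)=\mu(\vt)\Big(\Grad\vu+\Grad^t\vu-\frac23\Div\vu\,\tn I\Big)+\eta(\vt)\Div\vu\,\tn I .
\]
The wall is rigid and insulating,
\begin{equation}\label{i4}
\vu|_{\partial\Omega}=0,\qquad \Grad\vt\cdot\vc n|_{\partial\Omega}=0 .
\end{equation}
The pressure $p(\vr,\vt)$, the internal energy $e(\vr,\vt)$ and the entropy $s(\vr,\vt)$ satisfy Gibbs' relation $\vt Ds=De+pD(1/\vr)$. For strong solutions, (\ref{i3}) is therefore equivalent to the local balance of total energy, to the entropy equation, and to
\begin{equation}\label{i5}
\vr\,\partial_\vt e\,(\partial_t\vt+\vu\cdot\Grad\vt)-\Div(\kappa\Grad\vt)=\tn S:\Grad\vu-\vt\,\partial_\vt p\,\Div\vu .
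\end{equation}

For gases, Feireisl and Novotn\'y \cite{FN09}, \cite{FN12} constructed global weak solutions and proved that they agree with a classical solution as long as there is one. Feireisl, Novotn\'y and Sun \cite{FNS} carried both results over to \emph{liquids}, whose viscosity may decrease with the temperature. These theorems leave open whether a weak solution is determined by its initial data. We show that for liquids it is not:

\begin{itemize}
\item Uniqueness fails for data as simple as a constant density, a constant temperature, and a small velocity that is smooth except for a jump across a sphere.
\item The competing solutions are strong for small $t>0$. Hence no local energy or entropy condition can tell them apart, and each of them is a limit of strong solutions with regularized data.
\item The data that admit uncountably many weak solutions are dense.
\end{itemize}

The reason is viscous heating. A velocity jump may spread into a wide layer that stays cool. It may also maintain, inside this layer, a thin hot film. The viscosity in the film is low, so the same stress produces there a high strain rate, and this supplies the heat that keeps the film hot.

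\begin{Remark}
The mechanism needs thermal softening and a large Prandtl number. We make no claim about fluids with constant viscosity.
\end{Remark}

For gases with constant transport coefficients, one-dimensional problems with discontinuous data are known to be well posed, see Jiang and Zlotnik \cite{JZ}, and Wang, Yu and Zhang \cite{WYZ}. The local theory of strong solutions in three dimensions applies to continuous data, see Abbatiello et al.\ \cite{ABCF}. Without viscosity, infinitely many weak solutions were obtained by convex integration by Chiodaroli, Feireisl and Kreml \cite{CFK}. We are not aware of an earlier example of non-uniqueness in the classes of \cite{FN09}, \cite{FNS}.

The idea of deriving non-uniqueness from several, or from unstable, forward self-similar solutions was developed for incompressible fluids by Jia and \v Sver\'ak \cite{JS}. It was realized with an external force by Albritton, Bru\'e and Colombo \cite{ABC}, \cite{ABC2}, and a computer-assisted proof without force was given by Hou, Wang and Yang \cite{HWY}. Self-similar compressible flows were constructed by Germain and Iwabuchi \cite{GI}. All these works use the scaling $|\vu|\sim t^{-1/2}$. Ours leaves the velocity and the temperature of order one, as in the work of Germain, Ghoul and Miura \cite{GGM} on the harmonic map flow. The physical effect is classical: viscous heating produces multiple steady shear flows at a given stress (Joseph \cite{Jo}, Gavis and Laurence \cite{GL}), and it governs the stability of adiabatic shearing (Dafermos and Hsiao \cite{DH}, Tzavaras \cite{Tz}).

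The hypotheses are collected in Section \ref{P}, and the main results are stated in Section \ref{m}. In Section \ref{s} we find two self-similar layers for the same jump, and show that for almost every jump there is an unstable one. In Section \ref{g} we attach to every layer an exact solution of (\ref{i1}--\ref{i4}). The proofs of the main results are completed in Section \ref{c}.

\section{Preliminaries, hypotheses}
\label{P}

\subsection{Constitutive relations}

Throughout the paper, $\Omega$ is a bounded domain of class $C^\infty$. The functions $p,e,s,\mu,\eta,\kappa$ are smooth for $\vr,\vt>0$, Gibbs' relation holds, and
\begin{equation}\label{P1}
\partial_\vt e>0,\qquad \kappa>0,\qquad \mu>0,\qquad\eta\ge0 .
\end{equation}

\subsection{Viscosity coefficients}

The decisive quantity is the longitudinal viscosity
\[
\nu(\vt)=\frac43\mu(\vt)+\eta(\vt).
\]
Fix $K\ge1$ and write $f\simeq g$ if $K^{-1}g\le f\le Kg$. We consider two types of liquids.

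\medskip\noindent
{\bf (P) Power law.} For all $\vr,\vt>0$,
\[
\nu(\vt)\simeq M(1+\vt)^{-\beta},\qquad\kappa(\vt)\simeq(1+\vt)^\alpha,\qquad
\partial_\vt e(\vr,\vt)-\frac{4a\vt^3}{\vr}\simeq(1+\vt)^\omega,
\]
where $M>0$, $a,\alpha,\omega\ge0$, and
\begin{equation}\label{P2}
\beta>1+\omega .
\end{equation}

\noindent
{\bf (A) Arrhenius law.} There are $\br>0$, $\vt_a>0$ and $\vt_*\ge0$ such that
\[
\nu(\vt)\simeq\exp(\vt_a/\vt),\qquad\kappa(\vt)\simeq1,\qquad\partial_\vt e(\br,\vt)\simeq1
\qquad\mbox{for }\vt_*<\vt<1 .
\]

\subsection{Weak solutions}

Weak solutions are understood as in \cite[Section 3.1]{FNS}. They satisfy the renormalized form of (\ref{i1}), equation (\ref{i2}) and the entropy inequality in the sense of distributions, together with the total energy balance and the thermal energy inequality integrated over $\Omega$. The following result will be used only to continue our solutions to large times.

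\begin{Proposition}[{\cite[Theorem 3.1]{FNS}}]\label{PP1}
Let the constitutive functions satisfy the structural hypotheses of \cite[Section 2]{FNS}. In particular, the pressure has a cold part of order $\vr^\gamma$ and a radiative part $a\vt^4/3$, $a>0$, the specific heat of the fluid is of order $(1+\vt)^\omega$, $\kappa$ is of order $(1+\vt)^\alpha$, and $\mu,\eta$ are Lipschitz and of order $(1+\vt)^{-\beta}$. Let
\[
\gamma>3,\qquad0\le\omega\le\frac12,\qquad0\le\beta\le4,\qquad\alpha\ge\frac{16}3+\beta .
\]
Then a weak solution exists on any bounded time interval for all initial data such that
\begin{equation}\label{P3}
\vr_0,\vt_0\in L^\infty(\Omega),\quad {\rm ess}\inf\vr_0>0,\quad{\rm ess}\inf\vt_0>0,\quad\vu_0\in L^2(\Omega;R^3).
\end{equation}
\end{Proposition}

These hypotheses are compatible with (P). An example is
\[
p=\vr^4+\vr\vt+\frac a3\vt^4,\quad e=\frac{\vr^3}3+\vt+\frac{a\vt^4}\vr,\quad
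\mu=\eta=\frac M{(1+\vt)^2},\quad\kappa=(1+\vt)^8 .
\]
They are also compatible with (A) for any $\vt_*>0$. It suffices to take in this example $\mu=\eta=\exp(\vt_a/\vt)$ for $\vt>\vt_*$, continued to a positive smooth function on $[0,\infty)$. Then $\beta=0$, so the weak-strong uniqueness principle \cite[Theorem 4.1]{FNS} applies as well.

\section{Non-uniqueness}
\label{m}

\subsection{Initial data, regular solutions}

Let $\mathcal B$ be an open ball with $\Ov{\mathcal B}\subset\Omega$. We choose coordinates so that $\mathcal B=\{|x|<2R\}$. Let $\chi\in C^\infty_c(\mathcal B\setminus\{0\})$ be radial, $0\le\chi\le1$, with $\chi=1$ near the sphere $|x|=R$. Given $\br,\bt,U>0$, we consider initial data $[\vr_0,\vt_0,\vu_0]$ with
\begin{equation}\label{m1}
\vu_0(x)=\vv_0(x)+U\chi(x)\,{\rm sgn}(|x|-R)\frac x{|x|},
\end{equation}
where
\begin{equation}\label{m2}
\left\{\begin{array}{l}
\vr_0>0,\ \vt_0>0\mbox{ and }\vv_0\mbox{ are smooth in }\Ov\Omega,\\[2pt]
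\vr_0,\vt_0\mbox{ are constant and }\vv_0=0\mbox{ near }\partial\Omega,\\[2pt]
{[\vr_0,\vt_0,\vv_0]}=[\br,\bt,0]\mbox{ in a neighborhood of }\Ov{\mathcal B}.
\end{array}\right.
\end{equation}
The simplest choice is $\vr_0\equiv\br$, $\vt_0\equiv\bt$, $\vv_0\equiv0$.

For a cylinder $I\times G$ we write $\tn W_q(I\times G)=W^{1,q}(I;L^q(G))\cap L^q(I;W^{2,q}(G))$.

\begin{Definition}\label{Dm1}
We call $[\vr,\vt,\vu]$ a \emph{regular solution} in $(0,T]$ if:
\begin{itemize}
\item $\vr,\vt>0$, and $\vr,1/\vr,\vt,1/\vt,\vu$ are bounded in $(0,T)\times\Omega$;
\item for some $q>5$ and all $t\in(0,T)$, we have $\vr\in W^{1,q}((t,T)\times\Omega)$ and $\vt,\vu\in\tn W_q((t,T)\times\Omega)$, and (\ref{i1}--\ref{i4}) hold almost everywhere;
\item $\Grad\vu,\Grad\vt\in L^2((0,T)\times\Omega)$, and $|\Grad\vu|+|\Grad\vt|\le Ct^{-1/2}$;
\item $[\vr,\vt,\vu](t,\cdot)\to[\vr_0,\vt_0,\vu_0]$ in $L^r(\Omega)$ as $t\to0$, for all $r<\infty$.
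\end{itemize}
\end{Definition}

A regular solution is a weak solution, and all balance laws hold for it as equalities. Indeed, they follow from the chain rule on any interval $[t,T]$, $t>0$, and the bounds in the definition allow us to let $t\to0$.

\subsection{Main results}

\begin{Theorem}\label{Tm1}
There are $M_0,\ep>0$ depending only on $K,\alpha,\beta,\omega$, and $\vt^*>0$ depending only on $K,\vt_a$, with the following property. Suppose that either
\begin{itemize}
\item[{\rm(i)}] {\rm(P)} holds, $M\ge M_0$, $\br>aM$, and
\[
\mathcal U=\big\{(U,\bt)\ \big|\ 1<\bt<2,\ M^{-\ep}<U<1/\log M\big\},\quad\mbox{or}
\]
\item[{\rm(ii)}] {\rm(A)} holds, $\vt_*<\vt^*$, and
\[
\mathcal U=\big\{(U,\bt)\ \big|\ \vt_*<\bt<\vt^*,\ \bt^3<U<\bt^2\big\}.
\]
\end{itemize}
Then $\mathcal U$ is a non-empty open set. For every $(U,\bt)\in\mathcal U$ and all data (\ref{m1}), (\ref{m2}), problem (\ref{i1}--\ref{i4}) has at least two regular solutions in some interval $(0,T]$.

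Moreover, there is a set $\mathcal N\subset R^2$ of measure zero, depending only on the liquid and on $\br$, such that for $(U,\bt)\in\mathcal U\setminus\mathcal N$ there are uncountably many regular solutions in a common interval $(0,T]$. In both statements, no two of the solutions agree on any interval $(0,t)$.
\end{Theorem}

For the pure Arrhenius law, $\vt_*=0$, the theorem imposes no condition on the size of the material constants.

\begin{Theorem}\label{Tm2}
Let the liquid satisfy the hypotheses of Proposition \ref{PP1}, together with {\rm(P)} and $M\ge M_0$, or with {\rm(A)} and $\vt_*<\vt^*$. Then the solutions of Theorem \ref{Tm1} extend to weak solutions on any bounded time interval. For every $r<\infty$, the initial data admitting uncountably many weak solutions are dense in the class (\ref{P3}) in the norm of $L^r(\Omega)\times L^r(\Omega)\times L^2(\Omega;R^3)$.
\end{Theorem}

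\begin{Remark}
The time shift $[\vr,\vt,\vu](\cdot+h)$ of a regular solution is strong up to the initial time. As $h\to0$, its data converge boundedly to $[\vr_0,\vt_0,\vu_0]$ in every $L^r$, $r<\infty$. Thus the solution operator for strong solutions has no continuous extension to the class (\ref{P3}). Note also that all our solutions satisfy $\Grad\vu\in L^r(0,T;L^\infty)$ for every $r<2$. In particular, each of them has a unique Lipschitz flow.
\end{Remark}

\section{Self-similar layers}
\label{s}

Fix $\br$ and put $c(\vt)=\partial_\vt e(\br,\vt)$. At distances of order $\sqrt t$ from the jump, the pressure, the convection, the change of density and the curvature are all of lower order. In the variable $y=\sqrt{\br}\,(|x|-R)$, what remains is
\begin{equation}\label{s1}
\partial_tv=\partial_y(\nu(\vt)\partial_yv),\qquad
\partial_t\vt=\frac1{c(\vt)}\Big(\partial_y(\kappa(\vt)\partial_y\vt)+\nu(\vt)|\partial_yv|^2\Big).
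\end{equation}
A \emph{profile} for $(U,\bt)$ is a pair of smooth functions on $R$, with $W$ odd and $\Theta>0$ even, such that $[v,\vt]=[W,\Theta](\xi)$, $\xi=y/\sqrt t$, solves (\ref{s1}), and $W(\infty)=U$, $\Theta(\infty)=\bt$.

We shall see in Step 1 below that all derivatives of a profile have Gaussian decay. The linearization of (\ref{s1}) at a profile therefore reads
\begin{equation}\label{s2}
L_0w=\partial_tw-\tn A(\xi)\partial_y^2w-t^{-1/2}\tn B(\xi)\partial_yw-t^{-1}\tn C(\xi)w,\qquad
\tn A={\rm diag}\Big[\nu(\Theta),\frac{\kappa(\Theta)}{c(\Theta)}\Big],
\end{equation}
where $\tn A-\tn A_\infty$, $\tn B$, $\tn C$ and their derivatives have Gaussian decay, and $\tn A_\infty$ is a constant positive diagonal matrix. We call the profile \emph{unstable} if
\[
L_0\big[t^\lambda f(y/\sqrt t)\big]=0\quad\mbox{for some }\lambda>0\mbox{ and some }f\in W^{1,2}(R;R^2),\ f\ne0 .
\]

Given a temperature increment $\delta>0$, introduce the Prandtl number and the normalized coefficients
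\[
P=\frac{\nu(\bt)c(\bt)}{\kappa(\bt)},\qquad
\hat\nu(z)=\frac{\nu(\bt+\delta z)}{\nu(\bt)},\quad
\hat\kappa(z)=\frac{\kappa(\bt+\delta z)}{\kappa(\bt)},\quad
\hat c(z)=\frac{c(\bt+\delta z)}{c(\bt)} .
\]
The next result uses neither (P) nor (A).

\begin{Theorem}\label{Ts1}
For each $A\ge1$ there is $C_A\ge2$ with the following property. Let $P\ge2$ and $2\le H\le B$, and suppose that
\begin{equation}\label{s3}
\begin{gathered}
A^{-1}\le\hat\nu,\hat\kappa,\hat c\le A\ \mbox{ in }[0,1],\qquad
B^{-1}\le\hat\nu,\hat\kappa,\hat c\le B\ \mbox{ in }[0,H],\\
\int_0^H\hat\kappa\D z\le A\int_{H/2}^H\hat\kappa\D z .
\end{gathered}
\end{equation}
Let $U>0$ satisfy
\begin{equation}\label{s4}
C_A\Big(\Lambda+\frac{B^{15}}P\Big)<\frac{U^2}{c(\bt)\delta}<\frac1{C_A\log P},
\qquad\mbox{where }\ \Lambda=\max_{[H/2,H]}\hat\nu\ \int_0^H\hat c\D z .
\end{equation}
Then $(U,\bt)$ has a profile with $\bt<\Theta(0)<\bt+\delta$, and another with $\bt+\delta<\Theta(0)<\bt+H\delta$.

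The second profile can be chosen unstable, unless $(U,\bt)$ belongs to a null set $\mathcal N$ that depends only on the functions $\nu,\kappa,c$.
\end{Theorem}

The proof occupies the remainder of this section.

\Step{1: The shooting map}

In terms of the stress $\Sigma=\nu W'$ and the heat flux $Q=-\kappa\Theta'$, a profile solves
\begin{equation}\label{s5}
W'=\frac\Sigma\nu,\qquad\Theta'=-\frac Q\kappa,\qquad
\Sigma'=-\frac\xi{2\nu}\Sigma,\qquad Q'=\frac{\Sigma^2}\nu-\frac{\xi c}{2\kappa}Q,
\end{equation}
with the coefficients evaluated at $\Theta$, and $[W,\Theta,\Sigma,Q](0)=[0,\Theta_0,\Sigma_0,0]$. Conversely, for any solution of this initial value problem, $W,Q$ are odd and $\Theta,\Sigma$ are even.

For each integer $j\ge2$, fix positive smooth functions on $R$ that agree with $\nu,\kappa,c$ in $[1/j,j]$ and are constant near $\pm\infty$. With these coefficients the solution is global. By the last two equations in (\ref{s5}), $|\Sigma|+|Q|\le C\exp(-3b\xi^2)$ for all sufficiently small $b>0$, locally uniformly in $(\Sigma_0,\Theta_0)$. Differentiating (\ref{s5}) gives Gaussian decay of all derivatives. This applies to every profile, since the range of its temperature lies in some interval $[1/j,j]$. We may define
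\[
\Phi(\Sigma_0,\Theta_0)=(W(\infty),\Theta(\infty)).
\]

Let a dot denote a derivative with respect to $\Sigma_0$ or $\Theta_0$. For small $b$, the variational equations show that
\[
Y=|\dot W|+|\dot\Theta|+\exp(b\xi^2)\big(|\dot\Sigma|+|\dot Q|\big)
\]
satisfies $Y'\le C\exp(-b\xi^2)Y$ and $|\dot W'|+|\dot\Theta'|\le C\exp(-b\xi^2)Y$ for $\xi\ge0$. Hence $(W,\Theta)(\xi)\to\Phi$ in $C^1_{\rm loc}(R^2)$ as $\xi\to\infty$. Let $\mathcal N$ be the union over $j$ of the sets of critical values of $\Phi$. It is a null set by Sard's theorem. From now on we fix $j$ so that $[\bt,\bt+H\delta]\subset(1/j,j)$.

In Steps 2--5 we replace $\Theta$ by $(\Theta-\bt)/\delta$, we divide $W$ and $U$ by $(c(\bt)\delta)^{1/2}$, and we divide $\xi$ by $(\kappa(\bt)/c(\bt))^{1/2}$. This preserves the form of (\ref{s5}) and the sign of $\det D\Phi$. The coefficients become $P\hat\nu$, $\hat\kappa$, $\hat c$, and the prescribed limit of $\Theta$ becomes $0$. In these steps, the constants hidden in $\lesssim$ depend only on $A$.

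We consider $\xi\ge0$ and $\Sigma_0\ge0$. The solution is constant if $\Sigma_0=0$. Otherwise $\Sigma$ is positive and decreasing, $Q>0$ for $\xi>0$, and $\Theta$ is strictly decreasing.

\Step{2: A bound on the stress}

Suppose that $\Theta_0\le H$ and $\Theta(\infty)\ge0$. Put
\[
I_\kappa=\int_0^H\hat\kappa\D z\le B^2,\qquad I_c=\int_0^H\hat c\D z\le B^2,\qquad
G(\xi)=\int_0^\xi\frac{\Sigma^2}{P\hat\nu}\D\zeta .
\]
Since $Q'=G'+\frac\xi2\hat c\,\Theta'$ and $Q=-\hat\kappa\Theta'$, we have
\begin{equation}\label{s6}
G(\xi)-\frac\xi2I_c\le Q(\xi)\le G(\xi),\qquad\int_0^\infty Q\D\xi\le I_\kappa .
\end{equation}
Condition (\ref{s4}) implies $B\le P$. Thus $\Sigma\ge\Sigma_0/2$ and $G(\xi)\ge\xi\Sigma_0^2/(4PB)$ in $[0,1]$. Integrating (\ref{s6}) over $(0,1)$, we obtain
\begin{equation}\label{s7}
\Sigma_0^2\le16PB^3 .
\end{equation}
The last equation in (\ref{s5}) now gives
\begin{equation}\label{s8}
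Q(\xi)\le16B^4\int_0^\xi\exp\Big(-\frac{\xi^2-\zeta^2}{4B^2}\Big)\D\zeta\lesssim B^5 .
\end{equation}

\Step{3: The cool region}

Suppose that $\Theta(\infty)=0$ and $\Theta(\xi_1)\le1$ for some $\xi_1\ge0$. For $\xi\ge\xi_1$, relations (\ref{s3}) and (\ref{s5}) yield
\[
\Sigma(\xi_1)\exp\Big(-\frac{A(\xi^2-\xi_1^2)}{4P}\Big)\le\Sigma(\xi)\le\Sigma(\xi_1)\exp\Big(-\frac{\xi^2-\xi_1^2}{4AP}\Big).
\]
Consequently,
\begin{equation}\label{s9}
W(\infty)-W(\xi_1)\lesssim\frac{\Sigma(\xi_1)}{\sqrt P},\qquad\mbox{and}\qquad
W(\infty)\gtrsim\frac{\Sigma_0}{\sqrt P}\ \mbox{ if }\xi_1=0 .
\end{equation}
Similarly,
\[
Q(\xi)\le Q(\xi_1)\exp\Big(-\frac{\xi^2-\xi_1^2}{4A^2}\Big)
+\frac AP\int_{\xi_1}^\xi\Sigma^2(\zeta)\exp\Big(-\frac{\xi^2-\zeta^2}{4A^2}\Big)\D\zeta .
\]
We integrate this over $(\xi_1,\infty)$, using
\[
\int_\zeta^\infty\exp\Big(-\frac{\xi^2-\zeta^2}{4A^2}\Big)\D\xi\lesssim\frac1{1+\zeta},\qquad
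\int_{\xi_1}^\infty\exp\Big(-\frac{\zeta^2-\xi_1^2}{2AP}\Big)\frac{{\rm d}\zeta}{1+\zeta}\lesssim\log P .
\]
The result is
\begin{equation}\label{s10}
\Theta(\xi_1)\lesssim\frac{Q(\xi_1)}{1+\xi_1}+\frac{\Sigma^2(\xi_1)}P\log P .
\end{equation}
Taking $\xi_1=0$ in (\ref{s9}) and (\ref{s10}), we conclude that
\begin{equation}\label{s11}
W(\infty)^2\gtrsim\frac1{\log P}\qquad\mbox{whenever }\Theta_0=1,\ \Theta(\infty)=0 .
\end{equation}

\Step{4: The hot film}

We now show that a much higher temperature is maintained by a \emph{smaller} jump. Suppose that $\Theta_0=H$ and $\Theta(\infty)=0$. Define $0<\xi_2\le\xi_1$ by $\Theta(\xi_2)=H/2$, $\Theta(\xi_1)=1$. By (\ref{s3}) and (\ref{s6}),
\[
I_\kappa\le A\int_0^{\xi_2}Q\D\xi\le A\xi_2G(\xi_2).
\]
On the other hand, $G$ is increasing, so
\[
I_\kappa\ge\int_{\xi_2}^{(2A+1)\xi_2}Q\D\xi\ge2A\xi_2G(\xi_2)-\frac{(2A+1)^2}4\xi_2^2I_c .
\]
Together these give $G(\xi_2)\lesssim\xi_2I_c$. As $\Sigma$ is decreasing, we also have
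$G(\xi_2)\ge\xi_2\Sigma^2(\xi_2)/(P\max_{[H/2,H]}\hat\nu)$. Therefore
\begin{equation}\label{s12}
\Sigma^2(\xi_1)\le\Sigma^2(\xi_2)\lesssim P\Lambda .
\end{equation}
By (\ref{s4}), $\Lambda\log P<C_A^{-2}$. For large $C_A$, the last term in (\ref{s10}) is thus absorbed by $\Theta(\xi_1)=1$, and (\ref{s8}) yields $\xi_1\lesssim Q(\xi_1)\lesssim B^5$. By (\ref{s7}),
\[
W(\xi_1)\le\xi_1\frac{B\Sigma_0}P\lesssim\frac{B^{15/2}}{\sqrt P}.
\]
Combining this with (\ref{s9}) and (\ref{s12}), we obtain
\begin{equation}\label{s13}
W(\infty)^2\lesssim\Lambda+\frac{B^{15}}P\qquad\mbox{whenever }\Theta_0=H,\ \Theta(\infty)=0 .
\end{equation}

\Step{5: Degree}

Write $\Phi=(\Phi_1,\Phi_2)$, put $\Sigma^*=5(PB^3)^{1/2}$, and consider the rectangles
\[
\mathcal O_+=(0,\Sigma^*)\times(0,1),\qquad\mathcal O_-=(0,\Sigma^*)\times(1,H).
\]
For $0\le\Theta_0\le H$ we have $\Phi_2(0,\Theta_0)=\Theta_0$, and $\Phi_2(\Sigma^*,\Theta_0)<0$ by (\ref{s7}). Hence the zeros of $\Phi_2$ on $\partial\mathcal O_\pm$ lie on the horizontal sides. At such a zero, for large $C_A$,
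\[
\Phi_1=0<U\ \mbox{ if }\Theta_0=0,\qquad\Phi_1>U\ \mbox{ if }\Theta_0=1,\qquad\Phi_1<U\ \mbox{ if }\Theta_0=H,
\]
by (\ref{s4}), (\ref{s11}) and (\ref{s13}).

Let $(\Sigma^*/2,h_\pm)$ be the center of $\mathcal O_\pm$. First deform $\Phi_1-U$ linearly into $\pm(\Theta_0-h_\pm)$, keeping $\Phi_2$ fixed. Then deform $\Phi_2$ linearly into $\Sigma^*/2-\Sigma_0$. Neither homotopy has a zero on $\partial\mathcal O_\pm$, so
\[
\deg\big(\Phi,\mathcal O_\pm,(U,0)\big)=\pm1 .
\]
This gives the two profiles. Their temperatures stay in the range where the coefficients were not modified. If $(U,\bt)\notin\mathcal N$, the profile in $\mathcal O_-$ can be chosen with $\det D\Phi<0$.

\Step{6: Instability}

We return to the original variables and show that a profile with $\det D\Phi<0$ is unstable. The equation $L_0[t^\lambda f(\xi)]=0$ reads
\begin{equation}\label{s14}
\lambda f-\frac\xi2f'=\tn Af''+\tn Bf'+\tn Cf .
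\end{equation}
We look for $f=(\varphi,\psi)$ with $\varphi$ odd and $\psi$ even. By the parity of the profile, this amounts to $\varphi(0)=\psi'(0)=0$. Let $f_1,f_2$ be the solutions of this kind with $(\varphi'(0),\psi(0))=(1,0)$ and $(0,1)$, respectively. Put
\[
\Delta(\lambda,\ell)=\det[f_1(\ell),f_2(\ell)].
\]
For $\lambda=0$, the functions $f_1,f_2$ are the derivatives of $(W,\Theta)$ with respect to the parameters $(W'(0),\Theta(0))$. By Step 1,
\[
\Delta(0,\ell)\to\nu(\Theta_0)\det D\Phi<0\quad\mbox{as }\ell\to\infty .
\]

If $\Delta(\lambda,\ell)=0$, some non-trivial combination $f$ of $f_1,f_2$ vanishes at $\ell$. Multiply (\ref{s14}) by $f$ and integrate by parts over $(0,\ell)$. The boundary terms vanish because $\tn A$ is diagonal, and we get
\begin{equation}\label{s15}
\Big(\lambda+\frac14\Big)\int_0^\ell|f|^2\D\xi+b\int_0^\ell|f'|^2\D\xi\le C_1\int_0^\ell\exp(-b\xi^2)|f|^2\D\xi,
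\end{equation}
with $b,C_1>0$ independent of $\lambda$ and $\ell$. It follows that $\Delta(C_1,\ell)\ne0$ for all $\ell>0$. Since $\Delta(C_1,\ell)=\ell+o(\ell)$ as $\ell\to0$, we have $\Delta(C_1,\ell)>0$ for all $\ell>0$.

Thus for every large $\ell$ there is $\lambda_\ell\in(0,C_1)$ with $\Delta(\lambda_\ell,\ell)=0$. Normalize the corresponding solutions in $L^2(0,\ell)$ and extend them by zero. By (\ref{s15}), they are bounded in $W^{1,2}(0,\infty)$, and the integral on the right-hand side is at least $1/(4C_1)$. A subsequence converges weakly in $W^{1,2}$, and by (\ref{s14}) locally in $C^1$, to a non-zero solution $f\in W^{1,2}(0,\infty)$ with $\lambda\ge0$ and $\varphi(0)=\psi'(0)=0$. If $\lambda=0$, then $f(\infty)=0$ contradicts $\det D\Phi\ne0$. Hence $\lambda>0$. Extending $f$ by parity completes the proof of Theorem \ref{Ts1}.

\begin{Remark}
With $\nu$ replaced by $\mu$, system (\ref{s1}) describes plane shear flows of an incompressible heat-conducting fluid exactly. Theorem \ref{Ts1} then gives two bounded flows, smooth for $t>0$, that start from the same plane vortex sheet.
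\end{Remark}

\section{Solutions with a prescribed layer}
\label{g}

In this section only (\ref{P1}) is assumed, and no spectral condition is imposed on the profile.

\begin{Theorem}\label{Tg1}
Let $[W,\Theta]$ be a profile for $(U,\bt)$, and let the data satisfy (\ref{m1}), (\ref{m2}). Then there is a regular solution in some interval $(0,T]$ whose temperature tends to $\Theta(0)$, as $t\to0$, along the particle paths starting on the sphere $|x|=R$.

If the profile is unstable, there are uncountably many such solutions in a common interval, and no two of them agree on any interval $(0,t)$.
\end{Theorem}

The linearized equations have coefficients of size $1/t$, so they amplify errors by a finite power of $t$. We first make the error smaller than this power by finitely many radial corrections, and then apply the contraction principle. This use of high-order approximate solutions is familiar from Grenier \cite{Gr}.

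\Step{1: Lagrangian coordinates}

Let $Z=[\vv,\theta]$ be the velocity and the temperature at time $t$ of the particle that starts at $x$. Put
\[
\vc X=x+\int_0^t\vv\D t',\qquad\tn D=\tn D[Z]=\int_0^t\nabla\vv\D t',\qquad\tn F=\tn I+\tn D,\qquad J=\det\tn F .
\]
The density of the particle is $\vr_0/J$. Equations (\ref{i2}), (\ref{i5}) and conditions (\ref{i4}) become
\begin{equation}\label{g1}
\begin{aligned}
\partial_t\vv&=\frac1{\vr_0}{\rm div}\big[J(\tn S-p\tn I)\tn F^{-t}\big],\\
\partial_t\theta&=\frac1{\vr_0\partial_\vt e}\Big({\rm div}\big[J\kappa\tn F^{-1}\tn F^{-t}\nabla\theta\big]
+J(\tn S-\theta\,\partial_\vt p\,\tn I):\nabla\vv\,\tn F^{-1}\Big),
\end{aligned}
\end{equation}
\begin{equation}\label{g2}
\vv|_{\partial\Omega}=0,\qquad\vc n\cdot\tn F^{-t}\nabla\theta|_{\partial\Omega}=0 .
\end{equation}
Here $\tn F^{-t}$ is the inverse transpose, $\tn S=\tn S(\theta,\nabla\vv\,\tn F^{-1})$, and the thermodynamic functions are evaluated at $(\vr_0/J,\theta)$. By the \emph{reduced system} we mean (\ref{g1}), (\ref{g2}) with $\tn D$ replaced by $0$ and with both pressure terms omitted.

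Our first approximation is $Z^*=[\vv^*,\theta^*]$, where
\[
\vv^*=\vv_0+\chi W(\xi)\frac x{|x|},\qquad\theta^*=\vt_0+\chi\big(\Theta(\xi)-\bt\big),\qquad
\xi=\frac y{\sqrt t},\quad y=\sqrt{\br}\,(|x|-R).
\]
For $t\le1$ it is bounded, $\theta^*$ is bounded away from zero, and
\begin{equation}\label{g3}
\sqrt t\,|\nabla Z^*|+t|\nabla^2Z^*|+t|\partial_tZ^*|\le C,\qquad|\tn D[Z^*]|\le C\sqrt t,\qquad|\nabla\tn D[Z^*]|\le C .
\end{equation}
For the last bound, note that $|\nabla^2\vv^*|\le Ct^{-1}|W''(\xi)|+Ct^{-1/2}$. Since $W''(0)=0$,
\[
\int_0^\infty|W''(y/\sqrt t)|\frac{{\rm d}t}t\le2\int_0^\infty|W''(\xi)|\frac{{\rm d}\xi}\xi<\infty .
\]

We look for $Z=Z^*+w$, where the velocity component of $w$ vanishes on $\partial\Omega$. The \emph{residual} $\Res(w)$ is the pair formed by the left-hand side minus the right-hand side of (\ref{g1}), and by $\vc n\cdot\tn F^{-t}\nabla\theta|_{\partial\Omega}$. Let $L$ be the linearization at $Z^*$ of the corresponding expression for the reduced system. Its principal part consists of a parabolic Lam\'e operator for the velocity and a heat operator for the temperature. Its boundary component is the normal derivative of the temperature.

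\Step{2: Weighted spaces, nonlinear terms}

Let $\sigma=1/4$. If the profile is unstable with exponent $\lambda$, let instead $\sigma=\min\{1/4,\lambda/2\}$. Fix $q>5$ such that
\begin{equation}\label{g4}
\frac3{2q}<\sigma .
\end{equation}
For $0<\tau\le T\le1$, put
\[
w^\tau(t,x)=w(\tau t,\sqrt\tau x),\qquad I=(1/2,1),\qquad\Omega_\tau=\tau^{-1/2}\Omega,\qquad Q_\tau=I\times\Omega_\tau .
\]
Let
\[
\tn T_\tau=W^{\frac12-\frac1{2q},q}(I;L^q(\partial\Omega_\tau))\cap L^q(I;W^{1-\frac1q,q}(\partial\Omega_\tau))
\]
be the space of boundary traces of gradients of functions in $\tn W_q(Q_\tau)$. It is an algebra, as $q>5$. The domains $\Omega_\tau$ are uniformly smooth, so the constants in all embedding, trace and product estimates below are independent of $\tau$. For $m>0$ we define Banach spaces $\X_m$ of corrections and $\Y_m$ of residuals by the norms
\begin{align*}
\|w\|_{\X_m}&=\sup_{0<\tau\le T}\tau^{-m}\|w^\tau\|_{\tn W_q(Q_\tau)},\\
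\|(f,g)\|_{\Y_m}&=\sup_{0<\tau\le T}\tau^{-m}\Big(\|\tau f^\tau\|_{L^q(Q_\tau)}+\|\sqrt\tau g^\tau\|_{\tn T_\tau}\Big).
\end{align*}
The velocity component of an element of $\X_m$ is required to vanish on $\partial\Omega$. We have
\begin{align}
\|w^\tau\|_{L^\infty(Q_\tau)}+\|\nabla w^\tau\|_{L^\infty(Q_\tau)}&\le C\tau^m\|w\|_{\X_m},\label{g5}\\
\|\tn D[w]^\tau\|_{W^{1,q}(I;W^{1,q}(\Omega_\tau))}&\le C\tau^{m+1/2}\|w\|_{\X_m}.\label{g6}
\end{align}
The first bound is the parabolic Sobolev embedding. For the second, note that $\tn D[w]^\tau=\sqrt\tau\,\tn D[w^\tau]$, and sum over $j\ge0$ the inequalities
\[
\int_{2^{-j-1}}^{2^{-j}}\|\nabla^kw^\tau\|_{L^q(\Omega_\tau)}\D t\le C\,2^{-j(1-\frac k2+\frac3{2q})}(2^{-j}\tau)^m\|w\|_{\X_m},\qquad k=1,2 .
\]
The space on the left of (\ref{g6}) is an algebra embedded in $L^\infty(Q_\tau)$, and its boundary traces lie in $\tn T_\tau$.

\begin{Lemma}\label{Lg1}
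Let $m,K_1>0$. For all sufficiently small $T$, and all $w_1,w_2$ with $\|w_i\|_{\X_\sigma}\le K_1$ and $w_1-w_2\in\X_m$,
\[
\|\Res(w_1)-\Res(w_2)-L(w_1-w_2)\|_{\Y_{m+\sigma}}\le C\|w_1-w_2\|_{\X_m},
\]
with $C$ independent of $T$.
\end{Lemma}

\noindent{\it Proof.}
We work in $Q_\tau$ and drop the superscript $\tau$. After rescaling, the pressure terms carry the factor $\sqrt\tau$. The interior residual, multiplied by $\tau$, has the form
\[
\partial_tZ-\mathcal F_1(\theta,\tn D)\nabla^2Z-\mathcal F_2(\theta,\nabla Z,\tn D,\sqrt\tau)\nabla\tn D-\mathcal F_3(\theta,\nabla Z,\tn D,\sqrt\tau).
\]
The functions $\mathcal F_i$ are smooth, and depend smoothly also on the point $\sqrt\tau x\in\Ov\Omega$. The reduced system is obtained by setting $\tn D$ and the last argument equal to zero.

Let $Z-Z^*$ lie on the segment joining $w_1$ and $w_2$. By (\ref{g3}), (\ref{g5}) and (\ref{g6}), the arguments of $\mathcal F_i$ are within $C\tau^\sigma$ of $(\theta^*,\nabla Z^*,0,0)$. For small $T$ they stay in a fixed compact subset of the domain of definition. Moreover, $\nabla^2Z^*$ is bounded, $\nabla^2(Z-Z^*)=O(\tau^\sigma)$ in $L^q$, and $\nabla\tn D=O(\sqrt\tau)$ in $L^\infty+L^q$. Thus the derivative of the residual in the direction $w=w_1-w_2$ differs from $Lw$ by
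\[
a_1\nabla^2w+a_2\nabla w+a_3w+a_4\tn D[w]+a_5\nabla\tn D[w],
\]
where
\[
\|a_1\|_{L^\infty}+\|(a_2,a_3)\|_{L^\infty+L^q}\le C\tau^\sigma,\qquad\|a_4\|_{L^\infty+L^q}+\|a_5\|_{L^\infty}\le C .
\]
By (\ref{g5}) and (\ref{g6}), the $L^q$ norm of this expression is at most $C\tau^{m+\sigma}\|w\|_{\X_m}$. Integration along the segment gives the interior estimate.

Near the boundary, $Z^*$ is constant and $\tn D[Z^*]=0$. The nonlinear part of the boundary residual is $\vc n\cdot(\tn F^{-t}-\tn I)\nabla\theta$. Expand $\tn F^{-t}-\tn I$ in a Neumann series and use (\ref{g6}) and the algebra property of $\tn T_\tau$. The difference of these expressions for $w_1$ and $w_2$ is then bounded in $\tn T_\tau$ by $C\tau^{m+\sigma+1/2}\|w\|_{\X_m}$. \hfill$\Box$

\Step{3: Inversion of $L$ for rapidly vanishing residuals}

\begin{Lemma}\label{Lg2}
For every sufficiently large $N$, the map $L:\X_N\to\Y_N$ is an isomorphism, and the norm of its inverse is bounded independently of $T\le1$.
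\end{Lemma}

\noindent{\it Proof.}
We use the $L^q$ theory of parabolic systems \cite{So}, \cite{DHP}. It provides a unique solution in $\tn W_q$, with the corresponding estimate, for a right-hand side in $L^q$, Neumann data in $\tn T_\tau$, and compatible initial data in $W^{2-2/q,q}$. The constant depends only on $q$, on the ellipticity and the bounds of the coefficients, on the modulus of continuity of the leading ones, and on the local smoothness of the boundary. By (\ref{g3}), these quantities are uniform in $\tau$ for the rescaled operator in $Q_\tau$. The value of $w^\tau$ at time $1/2$ is a dilation of the value of $w^{\tau/2}$ at time $1$. Hence, if $Lw=(f,g)$,
\[
\|w^\tau\|_{\tn W_q(Q_\tau)}\le C_0\Big(\|w^{\tau/2}\|_{\tn W_q(Q_{\tau/2})}+\|\tau f^\tau\|_{L^q(Q_\tau)}+\|\sqrt\tau g^\tau\|_{\tn T_\tau}\Big),
\]
with $C_0$ independent of $\tau$. If $2^N\ge2C_0$, this gives
\begin{equation}\label{g7}
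\|w\|_{\X_N}\le2C_0\|Lw\|_{\Y_N}\quad\mbox{for all }w\in\X_N .
\end{equation}
To solve $Lw=(f,g)\in\Y_N$, multiply the data by $\phi(t/h)$, where $\phi$ is smooth, $\phi=0$ in $[0,1]$ and $\phi=1$ in $[2,\infty)$. The truncated data are bounded in $\Y_N$ uniformly in $h$. The truncated problem has a solution that vanishes for $t\le h$, and therefore belongs to $\X_N$. By (\ref{g7}), we may pass to a weak limit as $h\to0$. \hfill$\Box$

\Step{4: The planar problem}

For small weights, $L_0$ may have growing modes, and it cannot be inverted by solving forward from $t=0$. There are, however, only finitely many such modes, and they can be integrated backward.

\begin{Lemma}\label{Lg3}
Let $0<m'<m$, and suppose that $\|\tau f^\tau\|_{L^q(I\times R)}\le C\tau^m$ for $\tau\le T$. Then $L_0w=f$ has a solution in $(0,T)\times R$ with $\|w^\tau\|_{\tn W_q(I\times R)}\le C'\tau^{m'}$ for $\tau\le T$.
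\end{Lemma}

\noindent{\it Proof.}
Let $\mathcal V(t,t')$ be the evolution operator of $L_0$ in $L^q(R;R^2)$. The Gaussian bounds for the fundamental solution \cite[Chapter 9]{Fr} give
\[
\|\partial_y^k\mathcal V(t,t')\|_{L^q\to L^q}\le C(t-t')^{-k/2},\qquad k=0,1,2,\quad\frac12\le t'<t\le1 .
\]
Let $\mathcal H(t)=\exp(t\tn A_\infty\partial_y^2)$. Write the spatial part of (\ref{s2}) as
$\tn A_\infty\partial_y^2w+\partial_y(b_2\partial_yw)+b_1\partial_yw+b_0w$, where the matrices $b_i(t,y)$ have Gaussian decay in $y$. Duhamel's formula reads
\[
\mathcal V(1,\tfrac12)-\mathcal H(\tfrac12)=\int_{1/2}^1\Big[\partial_y\mathcal H(1-t)\,b_2\partial_y+\mathcal H(1-t)(b_1\partial_y+b_0)\Big]\mathcal V(t,\tfrac12)\D t .
\]
The integrand is a compact operator for $t\in(1/2,1)$, because $\mathcal V(t,\frac12)$ maps $L^q$ to $W^{2,q}$ and multiplication by $b_i$ is compact from $W^{1,q}$ to $L^q$. Its norm is at most $C(1-t)^{-1/2}(t-\frac12)^{-1/2}$. Hence the integral is compact. The operator
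\[
\mathcal Ph=\mathcal V(1,\tfrac12)\big[h(\sqrt2\,\cdot)\big]
\]
is thus a compact perturbation of an operator of norm at most $2^{-1/(2q)}<1$. Its spectrum in $\{|z|\ge1\}$ is therefore finite.

Choose $r\in(2^{m'},2^m)$ such that the circle $|z|=r$ does not meet the spectrum. Let $\Pi_-$ and $\Pi_+$ be the Riesz projections for the interior and the exterior of this circle. Then $\mathcal P$ is invertible on the range of $\Pi_+$, and for some $r_-<r<r_+$,
\[
\|\mathcal P^k\Pi_-\|\le Cr_-^k,\qquad\|\mathcal P^{-k}\Pi_+\|\le Cr_+^{-k},\qquad k\ge0 .
\]
Put $\tau_j=2^{-j}T$. By the scale invariance of $L_0$, a sequence $h_j\in L^q$ has the form $h_j=w(\tau_j,\sqrt{\tau_j}\,\cdot)$ for a solution of $L_0w=f$ as soon as
\[
h_j=\mathcal Ph_{j+1}+g_j,\qquad g_j=\int_{1/2}^1\mathcal V(1,t)\,\tau_jf^{\tau_j}(t)\D t,\qquad j\ge0 .
\]
Here $\|g_j\|_{L^q}\le Cr^{-j}$. The sequence
\[
h_j=\sum_{k=0}^\infty\mathcal P^k\Pi_-g_{j+k}-\sum_{k=1}^j\mathcal P^{-k}\Pi_+g_{j-k}
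\]
solves the recurrence, and $\|h_j\|_{L^q}\le Cr^{-j}$. The corresponding solution satisfies $\|w(t,\sqrt t\,\cdot)\|_{L^q}\le Ct^{m'}$. The lemma follows from the interior estimate
\begin{equation}\label{g8}
\|w^\tau\|_{\tn W_q(I\times R)}\le C\Big(\|w^\tau\|_{L^q((1/4,1)\times R)}+\|L_0w^\tau\|_{L^q((1/4,1)\times R)}\Big).
\end{equation}
\hfill$\Box$

\Step{5: Radial corrections}

For a planar function $h=(h_1,h_2)(t,y)$, put
\[
\langle h\rangle(t,x)=\Big[h_1(t,y)\frac x{|x|},\,h_2(t,y)\Big],\qquad y=\sqrt{\br}\,(|x|-R).
\]
We call a function \emph{radial} if it has this form and is supported, for all $t$, in a fixed compact subset of $\mathcal B\setminus\{0\}$. A radial residual is understood to have zero boundary component. For radial functions, the norms in $Q_\tau$ are comparable to $\tau^{-1/q}$ times the corresponding norms in $I\times R$.

Let $\zeta\in C_c^\infty(\mathcal B\setminus\{0\})$ depend only on $|x|$, and let $\|h^\tau\|_{\tn W_q(I\times R)}\le C\tau^{m+1/q}$. Then
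\begin{equation}\label{g9}
\zeta\langle h\rangle\in\X_m,\qquad L(\zeta\langle h\rangle)-\zeta\langle L_0h\rangle\in\Y_{m+1/2}.
\end{equation}
Indeed, for plane longitudinal motions with density $\br$ the reduced system is exactly (\ref{s1}). In the rescaled variables, every derivative falling on $\zeta$, $\chi$ or $x/|x|$ produces a factor $\sqrt\tau$. Finally, $\Theta-\bt$ and the derivatives of the profile are $O(\sqrt\tau)$ where $\chi\ne1$.

Combining (\ref{g9}) with Lemma \ref{Lg3}, and taking $\zeta=1$ on the support of $f$, we obtain:
\begin{equation}\label{g10}
\begin{array}{c}
\mbox{if $f\in\Y_m$ is radial and $0<m'<m$,}\\[2pt]
\mbox{there is a radial $w\in\X_{m'}$ such that $Lw-f\in\Y_{m'+1/2}$.}
\end{array}
\end{equation}

\Step{6: Construction of a solution}

Fix an integer $N\ge1$ as in Lemma \ref{Lg2}, with $N>\lambda+1$ in the unstable case.

In $\Omega\setminus\mathcal B$ we have $Z^*=[\vv_0,\vt_0]$. There, equations (\ref{g1}) determine recursively the Taylor coefficients $Z_k(x)$ at $t=0$ of a formal solution. By (\ref{m2}), for $k\ge1$ they are smooth and vanish near $\partial\mathcal B$ and $\partial\Omega$. Put $w^o=\sum_{k=1}^Nt^kZ_k$ outside $\mathcal B$, and $w^o=0$ in $\mathcal B$. Then $w^o\in\X_\sigma$, and its residual is $O(t^N)$ outside $\mathcal B$.

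The equations are local in $x$, and in $\mathcal B$ they are invariant under orthogonal transformations. Hence, for radial $w\in\X_\sigma$ and small $T$,
\[
\Res(w^o+w)=\Res^o+\Res^i(w),
\]
where $\Res^o\in\Y_N$ is independent of $w$, and $\Res^i(w)$ is radial.

The profile solves (\ref{s1}). By (\ref{g3}) and the observations following (\ref{g9}), $\tau\Res^i(0)^\tau=O(\sqrt\tau)$ uniformly in $Q_\tau$. Since $|Q_\tau|\le C\tau^{-3/2}$,
\begin{equation}\label{g11}
\Res^i(0)\in\Y_{m_0},\qquad m_0=\frac12-\frac3{2q}>\sigma .
\end{equation}

\begin{Lemma}\label{Lg4}
Let $w\in\X_\sigma$ be radial, let $\Res^i(w)\in\Y_m$, and let $\sigma\le m'<m\le N$. After decreasing $T$, there are a radial $\tilde w\in w+\X_{m'}$ with $\Res^i(\tilde w)\in\Y_N$, and $z\in\X_N$ with $\Res(w^o+\tilde w+z)=0$.
\end{Lemma}

\noindent{\it Proof.}
Let $m''=\max\{m',m-\sigma/2\}$. By (\ref{g10}), there is a radial $w'\in\X_{m''}$ with $Lw'+\Res^i(w)\in\Y_{m''+1/2}$. After decreasing $T$, Lemma \ref{Lg1} gives
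\[
\Res^i(w+w')\in\Y_{m''+\sigma}\subset\Y_{m+\sigma/2}.
\]
Repeating this finitely many times, we arrive at $\tilde w$.

Now consider the map
\[
z\mapsto-L^{-1}\big[\Res(w^o+\tilde w+z)-Lz\big]
\]
on the ball in $\X_N$ centered at zero with radius $1+4C_0\|\Res(w^o+\tilde w)\|_{\Y_N}$. This radius does not grow when $T$ decreases. By Lemmas \ref{Lg1} and \ref{Lg2}, and since $\|\cdot\|_{\Y_N}\le T^\sigma\|\cdot\|_{\Y_{N+\sigma}}$, the map has Lipschitz constant at most $CT^\sigma$. For small $T$ it is a contraction of the ball into itself. Its fixed point is the required $z$. \hfill$\Box$

\medskip

By (\ref{g11}), Lemma \ref{Lg4} applies with $w=0$, $m=m_0$, $m'=\sigma$. It yields a radial $\tilde w\in\X_\sigma$ with $\Res^i(\tilde w)\in\Y_N$, and a solution $Z\in Z^*+\X_\sigma$ of (\ref{g1}), (\ref{g2}).

\Step{7: The unstable case}

Let $h=t^\lambda f(y/\sqrt t)$ solve $L_0h=0$, with $0\ne f\in W^{1,2}(R;R^2)\subset L^q(R;R^2)$. By (\ref{g8}), $\|h^\tau\|_{\tn W_q(I\times R)}=C\tau^\lambda$. By (\ref{g4}) and (\ref{g9}),
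\[
w_\lambda=\chi\langle h\rangle\in\X_{\lambda-1/q}\subset\X_\sigma,\qquad Lw_\lambda\in\Y_{\lambda-1/q+1/2}.
\]
For any $b\in R$ and small $T$, Lemma \ref{Lg1} therefore gives
\[
\Res^i(\tilde w+bw_\lambda)\in\Y_m,\qquad m=\lambda-\frac1q+\sigma>\lambda .
\]
We apply Lemma \ref{Lg4} with some $m'\in(\lambda,m)$. We obtain a solution $Z_b$ in an interval $(0,T_b]$ such that
\[
Z_b-\big(Z^*+w^o+\tilde w+bw_\lambda\big)\in\X_{m'} .
\]
By (\ref{g5}),
\[
\lim_{t\to0}t^{-\lambda}\|Z_b(t)-Z_{b'}(t)\|_{L^\infty(\Omega)}=|b-b'|\,\|f\|_{L^\infty(R)} .
\]
So these solutions differ at all small positive times. For some $T>0$, the set of $b$ with $T_b\ge T$ is uncountable.

\Step{8: Return to Eulerian coordinates}

Let $Z\in Z^*+\X_\sigma$ be any of the solutions constructed above. By (\ref{g3}) and (\ref{g5}),
\[
|Z-Z^*|\le Ct^\sigma,\qquad|\nabla Z|\le Ct^{-1/2},\qquad|\tn D|\le C\sqrt t .
\]
Extend $\vc X(t,x)-x$ by zero outside $\Omega$. For small $T$ this function has Lipschitz constant at most $1/2$. Thus $\vc X(t,\cdot)$ is a bi-Lipschitz map of $R^3$ onto itself that fixes the complement of $\Omega$ pointwise, and so it maps $\Omega$ onto $\Omega$. By (\ref{g3}) and (\ref{g6}), it belongs to $W^{1,q}(t,T;W^{2,q}(\Omega))$ for each $t>0$. Define
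\[
[\vr,\vt,\vu](t,\vc X(t,x))=[\vr_0/J,\theta,\vv](t,x).
\]
These functions have the bounds and the regularity required in the first two items of Definition \ref{Dm1}, and they solve (\ref{i1}--\ref{i4}).

Next, $\|\nabla Z^*(t)\|^2_{L^2}\le Ct^{-1/2}$ and $\|\nabla(Z-Z^*)(t)\|_{L^2}^2\le Ct^{2\sigma-1}$. Hence $\Grad\vu$ and $\Grad\vt$ are square integrable in $(0,T)\times\Omega$. As $t\to0$, we have $J\to1$ and $\vc X\to x$ uniformly, while $Z^*\to[\vu_0,\vt_0]$ locally uniformly away from the sphere $|x|=R$. So the initial data are attained in every $L^r$, $r<\infty$, and the solution is regular.

For $|x|=R$ we have $\theta(t,x)=\Theta(0)+O(t^\sigma)$. Finally, $\vu\in L^1(0,T;W^{1,\infty})$ determines its flow $\vc X$ uniquely. Distinct Lagrangian solutions therefore give distinct Eulerian ones. This proves Theorem \ref{Tg1}.

\section{Proofs of the main results}
\label{c}

\subsection{Proof of Theorem \ref{Tm1}}

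Two profiles with different values of $\Theta(0)$ give, by Theorem \ref{Tg1}, two regular solutions that agree on no interval $(0,t)$. An unstable profile gives uncountably many. It remains to verify (\ref{s3}) and (\ref{s4}) for $(U,\bt)\in\mathcal U$.

\medskip\noindent{\bf Case (i).}
All constants depend only on $K,\alpha,\beta,\omega$. Take
\[
\delta=1,\qquad H=M^{\ep_1},\qquad\ep_1=\frac1{30(1+\alpha+\beta)} .
\]
Since $\br>aM$, the radiative term $4a\vt^3/\br$ is bounded for $\vt\le2+H$. Thus $P$ is comparable to $M$, and $c(\bt)$ is comparable to $1$. In $[0,H]$, the functions $\hat\nu,\hat\kappa,\hat c$ are comparable to $(1+z)^{-\beta}$, $(1+z)^\alpha$, $(1+z)^\omega$, respectively. Hence (\ref{s3}) holds with $A$ independent of $M$ and with $B=CH^{\alpha+\beta}$. Moreover,
\[
\Lambda\le CM^{-\ep_1(\beta-1-\omega)},\qquad\frac{B^{15}}P\le CM^{-1/2}.
\]
In view of (\ref{P2}), we can fix $\ep$ with $0<2\ep<\min\{1/2,\ep_1(\beta-1-\omega)\}$. For large $M$, the interval $M^{-\ep}<U<1/\log M$ is non-empty, and (\ref{s4}) holds throughout it.

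\medskip\noindent{\bf Case (ii).}
All constants depend only on $K$ and $\vt_a$. Take
\[
\delta=\bt^2,\qquad H=\bt^{-1/2}.
\]
For small $\bt$ we have $\bt+H\delta<1$ and $\bt H\le1$. Thus $\hat\kappa$, $\hat c$ and $c(\bt)$ are comparable to $1$, and $P$ is comparable to $\exp(\vt_aH^2)$. The function $\hat\nu(z)$ is comparable to $\exp(-\vt_az/(1+\bt z))$, so
\[
C^{-1}\exp(-\vt_az)\le\hat\nu(z)\le C\exp(-\vt_az/2)\quad\mbox{in }[0,H].
\]
Hence (\ref{s3}) holds with $A$ independent of $\bt$ and with $B=C\exp(\vt_aH)$. Moreover,
\[
\Lambda+\frac{B^{15}}P\le CH\exp(-\vt_aH/4)+C\exp\big(\vt_a(15H-H^2)\big)=o(\bt^4),\qquad\frac1{\log P}\ge C^{-1}\bt
\]
as $\bt\to0$. For $\bt^3<U<\bt^2$ we have $\bt^4<U^2/\delta<\bt^2$. So (\ref{s4}) holds whenever $\bt<\vt^*$, with $\vt^*$ small enough. This completes the proof of Theorem \ref{Tm1}.

\subsection{Proof of Theorem \ref{Tm2}}

The value at time $T$ of a regular solution belongs to the class (\ref{P3}). Proposition \ref{PP1} provides a weak solution starting from this value. The integral identities and inequalities in the weak formulation are additive over adjacent time intervals. Therefore the concatenation is a weak solution with the original data.

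To prove density, fix $\br$ as in Theorem \ref{Tm1} and $(U,\bt)\in\mathcal U\setminus\mathcal N$. Any data in the class (\ref{P3}) can be approximated in $L^r\times L^r\times L^2$ by smooth data whose density and temperature are positive, and constant near $\partial\Omega$, and whose velocity has compact support. Using a cut-off function supported in the ball of radius $4R$ around an interior point, replace these data by $[\br,\bt,0]$ in a neighborhood of the concentric closed ball of radius $2R$. Then add the jump in (\ref{m1}). The change is bounded uniformly in $R$ and is supported in a ball of radius $4R$. It therefore tends to zero in $L^r\times L^r\times L^2$ as $R\to0$. The new data satisfy (\ref{m1}), (\ref{m2}), so they admit uncountably many weak solutions. This proves Theorem \ref{Tm2}.

\end{document}
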